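\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}

\title[Toric Severi varieties with arbitrary tangency]{Toric Severi varieties with arbitrary tangency: degeneration and irreducible components}
\author{Claude}
\date{Autonomous unpublished manuscript}

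\begin{document}

\begin{abstract}
Curves of genus $g$ in a complex toric surface with prescribed contact orders along the toric boundary form a generalized Severi variety. Its components carry two topological invariants: a sublattice, and a class which refines a Weil pairing. The second is special to higher contact orders, and it obstructs degeneration to rational curves.

We prove that, for every polygon and all contact orders, each component of genus $g\geq2$ degenerates to a component of genus $g-1$ with the same contact orders. We then show that the two invariants classify the components in every genus, provided that there are at least $13$ contact points and that every line through the origin misses at least $7$ of the contact vectors. For coprime contact orders these numbers can be lowered to $10$ and $5$, and the bound $5$ is sharp.

\noindent\textbf{MSC 2020 Classification}: 14H10 (primary), 14M25, 14T90 (secondary).

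\noindent\textbf{Keywords}: Severi varieties, double ramification loci, monodromy, tropical curves.
\end{abstract}

\maketitle

\section{Introduction}

Covers of $\PP^1$ of fixed genus, with prescribed ramification over $0$ and $\infty$ and simple ramification elsewhere, form a double Hurwitz space. This space can be reducible. If all ramification orders over $0$ and $\infty$ are divisible by $d$, then the covering function may or may not be a $d$th power, and this property is invariant under deformation. The components of these spaces can be studied through the action of the braid group on tuples of permutations \cite{Wa}.

Replacing one function by two leads to curves in a toric surface with prescribed contact orders along the boundary. Modulo translations, they form the double double ramification locus in the moduli space of pointed curves. Finding the components whose general member is birational onto its image is the \emph{Severi problem with tangency conditions}.

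\subsection{Context: tangency and the Severi problem}
Harris proved that plane curves of given degree and genus form an irreducible family \cite{Ha}. Zahariuc extended this to arbitrary tangency with one line \cite{Za}. On other toric surfaces irreducibility can fail \cite{Ty}, and Lang and Tyomkin bounded the number of components from below by counting sublattices \cite{LT}. Christ, He and Tyomkin proved degeneration and irreducibility theorems for classes of $h$-transverse polygons, with restrictions on the tangency profile \cite{CHT22,CHT25}.

The method of Harris is to degenerate to rational curves and then study the monodromy of their nodes. With arbitrary contact orders the first step can fail. If all contact orders are divisible by $m$, the curve carries two $m$-torsion line bundles. Their Weil pairing, the \emph{correlator} of Blomme, Carocci and Urundolil Kumaran \cite{BCK}, is constant in families. A component on which it is nontrivial does not degenerate to rational curves with the same contact orders. We ask how far such a component does degenerate, and whether there are any further invariants.

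\subsection{Results and techniques}
We work over $\CC$. Let $N$ be a lattice of rank two and $T=N\otimes\CC^*$. Fix nonzero \emph{contact vectors} $v_1,\dots,v_n\in N$ which sum to zero and span $N_\RR$. Their lattice lengths $w_i$ are the \emph{contact orders}. Let $\cM_g(v)$ be the moduli space of smooth connected pointed curves $(C,p_1,\dots,p_n)$ of genus $g$ with a map
\[
f\colon C\smallsetminus\{p_1,\dots,p_n\}\to T
\]
such that every character $\chi$ has order $\chi(v_i)$ at $p_i$. A \emph{Severi component} of genus $g$ is an irreducible component of $\cM_g(v)$ whose general member is birational onto its image.

Placed head to tail in cyclic order, the $v_i$ bound the Newton polygon $\Delta$ of the image curves. We put one of its vertices at the origin. A component $V$ \emph{degenerates to} a component $U$, written $U\prec V$, if the image curves of $U$, with their labelled boundary points, are limits of those of $V$ in the toric surface of $\Delta$.

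\smallskip
\noindent\textbf{Degeneration.} The first result has no hypothesis on the polygon or on the contact orders.

\begin{theorem}\label{thmA}
Every Severi component of genus $g\geq 2$ degenerates to a Severi component of genus $g-1$ with the same contact vectors.
\end{theorem}

\noindent\textbf{Classification.} Let $L_0\subset N$ be the lattice spanned by the $v_i$. A map $f$ induces a homomorphism $\varphi\colon H_1(C,\ZZ)\to N/L_0$. Write its image as $L/L_0$, and for a symplectic basis $a_j,b_j$ put
\[
c=\sum_{j=1}^g\varphi(a_j)\wedge\varphi(b_j)\in\Lambda^2(L/L_0).
\]
This group is cyclic of order $m(L)$, the largest integer dividing all the $v_i$ in $L$. Call a pair $(L,c)$ \emph{admissible in genus $g$} if it arises from some homomorphism $\varphi$. For $g=0$ this means that $L=L_0$. For $g=1$ it means that $c$ generates $\Lambda^2(L/L_0)$. For $g\geq2$ every pair is admissible. Let $I(L)$ be the number of points of $L$ in the interior of $\Delta$.

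\begin{theorem}\label{thmB}
Assume one of the following.
\begin{enumerate}[\upshape(i)]
\item We have $n\geq13$, and every line through the origin misses at least $7$ of the $v_i$.
\item We have $\gcd(w_1,\dots,w_n)=1$ and $n\geq10$, and every line through the origin misses at least $5$ of the $v_i$.
\end{enumerate}
Then for every $g\geq 0$, the map $V\mapsto(L,c)$ is a bijection from the Severi components of genus $g$ to the pairs which are admissible in genus $g$ and satisfy $I(L)\geq g$. In particular, for $g\geq2$ the number of components is
\[
\sum_{L_0\subset L\subset N,\ I(L)\geq g} m(L).
\]
A component of positive genus degenerates to genus zero if and only if $c=0$.
\end{theorem}

Vectors are counted with multiplicity. For $\PP^1\times\PP^1$, hypothesis (i) asks for seven contact points on the two boundary sections together and seven on the two boundary fibers together, of any orders. Permuting equal contact vectors does not change $(L,c)$, so the theorem also holds for unlabelled contact points.

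Some hypothesis is needed: Example~\ref{ex-kite} shows that $5$ cannot be replaced by $4$ in (ii), however large $n$ is. We do not classify the components when both (i) and (ii) fail, and we do not claim that the other three constants are optimal.

The proof of Theorem~\ref{thmA} is tropical. Positivity of the Hodge bundle produces a tropical curve with a vertex of genus one. If the component does not degenerate, this vertex can be moved to any other vertex of the curve, and we use this freedom to run an infinite descent on the weight of an edge. For Theorem~\ref{thmB}, a character sum estimate classifies maps from curves of arithmetic genus at most three. Theorem~\ref{thmA} and the monodromy of nodes then carry the classification to all genera.

\subsection{Wider context and related work}
The idea of lowering the genus by finding a contracted tropical edge of unbounded length is due to Christ, He and Tyomkin \cite{CHT22,CHT23}, and we use their tropicalization of one-parameter families. They find this edge by manipulating floor decomposed curves. Our argument needs no floors, which is why it applies to all polygons and contact orders. Moments of edges appear in Mikhalkin's work \cite{Mi17}. The description of generic curves and walls in \S\ref{sec-moments} is a variant of results in \cite{GM,Mi05}. The class of a node is a form of Lang's obstruction map \cite{La}, and Example~\ref{ex-kite} adapts the kites of \cite{LT}.

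\subsection{Outline}
In \S\ref{sec-curves} we collect the deformation theory that we need and describe the invariants $(L,c)$. In \S\ref{sec-degeneration} we prove Theorem~\ref{thmA}. In \S\ref{sec-classification} we prove Theorem~\ref{thmB} and give examples.

\section{Curves with prescribed contact orders}\label{sec-curves}

\subsection{Severi components and their nodes}
Write $P=p_1+\dots+p_n$. The space $\cM_g(v)$ is a $T$-torsor over the locus in $\cM_{g,n}$ where $\sum v_i\otimes[p_i]$ vanishes in $N\otimes\Pic^0(C)$. Its components therefore have dimension at least $n+g-1$. The next lemma is standard.

\begin{lemma}\label{lem-dim}
\begin{enumerate}[\upshape(1)]
\item A Severi component has dimension $n+g-1$, and its tangent space at a general point is $H^0(\omega_C(P))$. If $n\geq4$, the general image curve is nodal and is smooth at its $n$ distinct boundary points.
\item An irreducible family in $\cM_g(v)$ whose images depend on $n+g-1$ parameters is dense in a Severi component.
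\item Let $n\geq10$, and let $Z$ be a prime divisor in a Severi component. Suppose that its general member is birational and has either two tangent smooth branches or three branches through a point of $T$. Then this point is respectively an ordinary tacnode or an ordinary triple point, and elsewhere the image curve is as in \textup{(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo torsion, the cokernel of $T_C(-P)\to N\otimes\cO_C$ is $\omega_C(P-D)$, where $D$ is the ramification divisor of $f$. At a general point of a family of birational maps, the tangent space injects into $H^0(\omega_C(P-D))$; see \cite{AC} and \cite[\S2]{CH}. The space $H^0(\omega_C(P))$ has dimension $n+g-1$, and every effective divisor of degree less than $n$ imposes independent conditions on it. This gives the dimension and the tangent space.

Consider the following features: a ramification point, two tangent branches, three concurrent branches, two branches through one boundary point, and a singular branch at the boundary. If one of them persists in a family, then differentiating gives a nontrivial linear condition on the jets of tangent vectors at the points concerned. It is supported on a divisor of degree at most $3$, which proves (1). A second feature, or a tangency of higher order, gives a second independent condition. The two are supported in degree at most $8$, which proves (3); compare \cite{DH}.

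For (2), factor the general map through a birational map of genus $g'\leq g$ with $n'\leq n$ contact points. Then $n'+g'\geq n+g$, so $g'=g$ and $n'=n$. By Riemann--Hurwitz, the cover has degree one.
\end{proof}

Let $W$ be the variety of curves with Newton polygon $\Delta$ together with $n$ boundary points at which they have the prescribed intersection multiplicities. Let $X$ be an image curve as in (1), with $n\geq 4$, or as in (3). Then $W$ is smooth at $X$, with tangent space $H^0(\omega_X(P))$.

Moreover, $W$ is smooth over the product of the versal deformation spaces of the singularities of $X$. For nodes this follows from $H^1(\omega_C(P))=0$. For a tacnode or a triple point, the Tjurina ideal has colength one in the conductor, and the extra linear condition is the nontrivial one in the proof above.

In particular, let $X$ be a general curve of a Severi component $U$, with $n\geq4$. Smoothing a set $A$ of its nodes gives a Severi component $U_A$, whose genus exceeds that of $U$ by $|A|$. Every component which degenerates to $U$ is of this form.

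\subsection{Topological invariants}\label{sec-invariants}
Put $G=N/L_0$. For an integral projective curve $X$, the isogeny $L_0\otimes\CC^*\to T$ with kernel $G$ gives an identification
\begin{equation}\label{eq-abel}
H^1(X,G)=\ker\bigl(L_0\otimes\Pic^0(X)\to N\otimes\Pic^0(X)\bigr).
\end{equation}
Distinct smooth points $p_i\in X$ admit a map $f$ with contact vectors $v_i$ exactly when $\sum v_i\otimes[p_i]$ lies in this kernel. With a suitable sign convention, the corresponding class is the homomorphism $\varphi\colon H_1(X,\ZZ)\to G$ induced by $f$.

We use the following theorem of Edmonds \cite{Ed}. \emph{Two surjections from the first homology of a closed oriented surface onto a finite abelian group $H$ lie in the same orbit of the mapping class group if and only if they define the same class in $H_2(H,\ZZ)=\Lambda^2H$.} Thus the orbits on $H^1(C,G)$ correspond to the admissible pairs $(L,c)$.

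An \emph{oriented node} of an image curve is an ordered pair $(q,q')$ of distinct points of $C$ with $f(q)=f(q')$. A path from $q$ to $q'$ maps to a loop in $T$. This defines the \emph{class} of the oriented node in $N/L$, which is constant in families. The lattice of $U_A$ is generated by the lattice of $U$ and the classes of the nodes in $A$. The vanishing cycles are contractible in $T$, so the invariant $c$ of $U_A$ is the image of that of $U$.

\section{Tropical curves and degeneration}\label{sec-degeneration}

This section proves Theorem~\ref{thmA}. The first three subsections set up the tools. In \S\ref{sec-move} we show that a vertex of genus one moves freely in a component which does not degenerate, and in \S\ref{sec-descent} we derive a contradiction.

\subsection{Moments of tropical curves}\label{sec-moments}
Let $K=\CC((t^\RR))$ be the field of Hahn series. A $K$-point of $\cM_g(v)$ has a tropicalization $h\colon\Gamma\to N_\RR$. The metric graph $\Gamma$ is the dual graph of the stable reduction. An oriented edge $e$ has a slope $u_e\in N$, whose lattice length is the \emph{weight} of $e$. The slopes are balanced at each vertex, and the ends have slopes $v_i$. Each vertex $x$ has a smooth pointed curve $C_x$ and a residual map $f_x$ to $T$, defined up to translation, whose contact vectors are the slopes at $x$.

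The \emph{type} of $h$ consists of the graph, the genera of the vertices, and the slopes. A type \emph{occurs} in a component $V$ if it is the type of a point of $V(K)$. An edge is \emph{contracted} if its slope is zero; every loop is contracted. To \emph{collapse} an edge is to let its length go to zero.

A vertex is \emph{spanning} if its slopes span $N_\RR$, and \emph{ordinary} if it is spanning and trivalent. It is \emph{flat} if it is trivalent with nonzero parallel slopes. A type is \emph{simple} if all its vertices are ordinary of genus zero. A simple type has no loops or multiple edges.

Let $\widehat\Gamma$ be obtained by joining all ends of $\Gamma$ at a new vertex $\infty$. The \emph{moment} of an oriented edge is $\mu_e=\det(h(x),u_e)$, for any point $x\in e$. By balancing, $\mu$ is a cycle in $H_1(\widehat\Gamma,\RR)$. The moments determine the positions of the spanning vertices. For a simple type, every small perturbation of the cycle $\mu$ is realized by a curve of that type. Set
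\[
\cR(h)=\{\xi\in H^1(\widehat\Gamma,\QQ):\xi(\mu)=0\}.
\]
Call a collection of points of $N_\RR$ \emph{generic} if their coordinates are linearly independent over $\QQ$. Points of $T(K)$ lying over them are also called generic. Their coordinates are algebraically independent over $\CC$. Perturbing moments shows that curves through $n+g-1$ generic points are dense in each simple type of genus $g$.

\begin{lemma}\label{lem-moments}
Let $h$ pass through $k$ generic points, and put $\rho=n-1+b_1(\Gamma)-k$.
\begin{enumerate}[\upshape(1)]
\item We have $\dim\cR(h)\leq\rho$. For a fixed type and a fixed $\rho$-dimensional subspace of $\cR(h)$, the points determine $\mu$ up to finitely many choices.
\item A contracted edge either gives a nonzero element of $\cR(h)$, or cuts off a contracted subgraph without ends.
\item A vertex with $s>0$ non-contracted edges, whose slopes have rank $d$, gives a subspace of $\cR(h)$ of dimension at least $s-1-d$.
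\item Suppose that $\rho\leq1$, no edge is contracted, and all vertices are spanning. Then all vertices are ordinary, apart from at most two of valence four. If there are two, they are joined by exactly two edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a non-contracted edge through each point. The moments of these edges are linearly independent over $\QQ$, so the corresponding $k$ cochains are independent modulo $\cR(h)$. Since $b_1(\widehat\Gamma)=n-1+b_1(\Gamma)$, this gives (1).

By balancing, a subgraph without ends maps into the convex hull of the points at which it is attached. A contracted edge has moment zero, and its cochain is a coboundary only if it disconnects $\widehat\Gamma$. This gives (2).

A rational relation $\sum\xi_eu_e=0$ among the non-contracted edges at $x$ is a cochain which annihilates $\mu$. All these edges lead to the component of $\widehat\Gamma\smallsetminus\{x\}$ containing $\infty$. So the cochain is a coboundary only if all the $\xi_e$ are equal. This gives (3).

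In (4), all valences are at most four by (3). Let $x,y$ be four-valent. Their relations $\xi_x,\xi_y$ can be scaled so that $\xi_x-\xi_y$ is the coboundary of a function $\psi$ with $\psi(\infty)=0$. Every other vertex is connected to $\infty$ in $\widehat\Gamma\smallsetminus\{x,y\}$, since otherwise its edges would map into the segment from $h(x)$ to $h(y)$. So $\psi$ vanishes outside $\{x,y\}$, and $\xi_x$ is constant on the edges at $x$ which do not lead to $y$. As $\xi_x$ is not constant and no slope is zero, at least two edges lead to $y$. These are parallel and $x$ is spanning, so there are exactly two. Three four-valent vertices would then form a connected component without ends.
\end{proof}

We refer to the second assertion of (1) as \emph{rigidity}.

\subsection{One-parameter families}\label{sec-families}
Let $V$ be a Severi component of genus $g\geq1$. A \emph{test family} in $V$ is an irreducible component $B$ of the curve in $V_K$ defined by $n+g-2$ generic point conditions. We replace $B$ by a smooth projective finite cover, and choose a semistable model over which the pointed curves extend to a split stable family. Let $\Sigma$ be the dual metric graph of this model, with a leg for each point of $B$ where the curve or the map degenerates.

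Each $b\in\Sigma$ has a tropical curve $h_b$, the tropicalization of the $K$-points which retract to $b$. We use the following standard properties; see \cite{CHT23} for the construction.
\begin{enumerate}[(F1)]
\item On an open edge or leg of $\Sigma$, the type is constant, and lengths and positions are affine functions. At an adjacent vertex, the edges whose length tends to zero are collapsed.
\item At a vertex $\beta$ of $\Sigma$, the pointed curves $C_x$ vary over a complete curve $B_\beta$. The types adjacent to $\beta$ are the types of stable limits at points of $B_\beta$. Every point at which some $C_x$ degenerates gives an edge or leg at $\beta$.
\item If the pointed curves at the endpoints of an edge $e$ have constant moduli on $B_\beta$, then the length of $e$ is harmonic at $\beta$.
\end{enumerate}
For (F3), the smoothing parameter of the node reduces to a rational section of the tensor product of the two tangent lines at the node. The orders of this section are the outgoing slopes of the length of $e$, and the line bundle has degree zero.

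The curves of $B$ cover a dense subset of $T$, so one of them passes through a further generic point. By Lemma~\ref{lem-moments}, its type is simple. Thus every test family contains a simple type.

\begin{lemma}\label{lem-hodge}
For some vertex $\beta$ of $\Sigma$, the curve $h_\beta$ has a vertex of genus one whose $j$-invariant is nonconstant on $B_\beta$.
\end{lemma}

\begin{proof}
A section of $\omega_C(P)$ which vanishes at $n+g-2$ general points is a general section. So $B$ passes through a general point of $V$ in a general direction. If $B$ were isotrivial, then the map from $V$ to the moduli space of curves of genus $g$ would be constant. All tropicalizations would then be trees, contradicting the existence of a simple type of genus $g$.

Hence the Hodge bundle has positive degree on $B$, and therefore on some $B_\beta$. On this $B_\beta$, some $C_x$ of positive genus has nonconstant moduli. Lemma~\ref{lem-moments}(1) gives $b_1(\Gamma)\geq g-1$, so $C_x$ has genus one.
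\end{proof}

\subsection{Realizing neighbouring types}
The \emph{cone} of a type consists of the lengths $\ell_e\geq0$ which satisfy $\sum_e\gamma_e\ell_eu_e=0$ for all $\gamma\in H_1(\Gamma,\ZZ)$. We only consider types for which all lengths can be positive.

\begin{lemma}\label{lem-realize}
Let $\tau$ be a type without contracted edges, in which at most one vertex is not ordinary. Suppose that all vertices have genus zero, except possibly one ordinary vertex of genus one.
\begin{enumerate}[\upshape(1)]
\item If $\tau$ occurs in $V$, then every curve in its cone, including the boundary, is the tropicalization of a point of $V(K)$.
\item If $\tau$ occurs in $V$ and has a four-valent vertex, then all three resolutions of this vertex occur in $V$.
\item If $\tau$ is simple, then it occurs in some Severi component.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the linear map
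\begin{equation}\label{eq-regular}
(\ell_e)\longmapsto\Bigl(\gamma\mapsto\sum_e\gamma_e\ell_eu_e\Bigr)\in N_\RR\otimes H^1(\Gamma,\RR)
\end{equation}
is surjective. A functional which annihilates its image amounts to numbers $a_e$, zero on the ends, with $\sum a_eu_e=0$ at each vertex. The three numbers at an ordinary vertex agree. Since no edge is contracted, every edge is connected to an end through ordinary vertices. So all $a_e$ vanish.

Let $Y$ be the normalization of the closure of $V/T$ in $\overline{\cM}_{g,n}$. Near a point of $Y$, the image in $N=H_1(T,\ZZ)$ of each vanishing cycle is constant. So every point of $Y$ has a type, and specialization in $Y$ preserves the slopes of existing edges. These are exactly the types which occur in $V$.

Take a point of type $\tau$ and coordinates $(s,z)$ on the deformation space of its stable curve. Here $z_e$ smooths the node $e$, and $s$ describes the components. Let $\eta$ be the $N_\CC$-valued logarithmic differential with residues $v_i$ and with period $2\pi i\,u_e$ on the vanishing cycle of $e$. If there is an elliptic component, we also require $\eta$ to have the same period as $d\log f$ on one of its two basic cycles. The period on the other is then a holomorphic function $F(s,z)$. The period along a cycle $\gamma$ of $\Gamma$ has the form
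\[
\sum_e\gamma_eu_e\log z_e+F_\gamma(s,z),
\]
with $F_\gamma$ holomorphic \cite[Ch.~III]{Fay}. The map $\exp\int\eta$ exists exactly when all these periods lie in $2\pi iN$.

The function $F$ is a submersion in $s$, because the elliptic vertex is spanning. Since \eqref{eq-regular} is surjective, we can eliminate the $F_\gamma$ by multiplying the $z_e$ by units. In suitable coordinates, the locus of maps is therefore the product of a smooth germ with the part of the group
\[
\Theta=\Bigl\{z:\ \prod_e z_e^{\gamma_eu_e}=1\text{ in }T\text{ for all }\gamma\Bigr\}
\]
which lies in a small polydisc. Each connected component of $\Theta$ gives one irreducible piece of this locus, and $V/T$ contains one of these pieces.

Choose $\theta\in\Theta$ in that piece and substitute $z_e=\theta_et^{\ell_e}$. This proves (1). The closure of the piece contains a curve in $\{z=0\}$ along which only the cross-ratio at the four-valent vertex varies. Completing this curve in $Y$ proves (2). For a simple type, the same construction applies to the unique stable curve with that graph. It gives maps through $n+g-1$ generic points, so (3) follows from Lemma~\ref{lem-dim}(2).
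\end{proof}

\subsection{Moving a vertex of genus one}\label{sec-move}
For the rest of this section, we assume that \emph{$V$ has genus $g\geq2$ and does not degenerate to genus $g-1$}. Put $k=n+g-2$.

\begin{lemma}\label{lem-loop}
No curve $h_b$ in a test family of $V$ has a loop.
\end{lemma}

\begin{proof}
Suppose that $h_b$ has a loop at $x$. Apply Lemma~\ref{lem-moments} to the curve obtained by deleting it. That curve has $b_1=g-1$ and $\cR=0$. So all vertices have genus zero, there is no second loop, and the remaining contracted edges form trees without ends. By stability, the only possible leaf of such a tree is $x$. Hence, apart from the loop, $x$ carries one contracted edge, or two edges of opposite slopes, or three spanning edges.

In each case there are finitely many possibilities for the pointed curve $C_x$. In the first case it has three special points. In the other two, $f_x$ takes the same value at the two branches of the loop. In the second case $f_x$ is a monomial map, so the two branches differ by a root of unity. In the third case $f_x$ is birational by Lemma~\ref{lem-dim}(2), so it has finitely many double points.

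By (F2) and (F3), the set of $b\in\Sigma$ for which $h_b$ has a loop is open, and the length of the loop is harmonic on it. This set is not all of $\Sigma$, and the length tends to zero at its boundary. By the maximum principle, the length tends to infinity along some leg.

Along this leg the spanning vertices stay fixed, by rigidity. They therefore belong to a single component of the stable limit at the corresponding point of $B(K)$. The normalization of this component has genus $g-1$ and carries a limit map with contact vectors $v_i$. Its image has Newton polygon $\Delta$, so it is the whole limit of the image curves. It passes through $k=n+(g-1)-1$ generic points. By Lemma~\ref{lem-dim}(2), it is a generic point of a Severi component $U\prec V$ of genus $g-1$. This contradicts our assumption.
\end{proof}

Let $\sigma$ be a simple type of genus $g-1$. Write $(\sigma,x)$ for the type obtained by giving the vertex $x$ genus one. To \emph{double} a segment of an edge $e$ is to replace it by two parallel edges whose positive weights sum to the weight of $e$. Write $\sigma[e]$ for any type obtained by doubling the whole of a bounded edge $e$.

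The type $\sigma[e]$ has two four-valent vertices. Each has one further edge on either side of the line containing $e$. Resolve both vertices, so that the two edges on one side attach to one copy of $e$ and the two on the other side attach to the other copy. This gives a simple type of genus $g$, which we call an \emph{opening} of $e$.

\begin{lemma}\label{lem-cusp}
In a test family of $V$, let $h_\beta$ have a vertex $x$ of genus one with nonconstant $j$-invariant. Then its type is $(\sigma,x)$ with $\sigma$ simple. For each edge $e$ at $x$, there is a direction at $\beta$ along which the type is $\sigma$ with an initial segment of $e$ doubled.
\end{lemma}

\begin{proof}
We have $\cR(h_\beta)=0$. As in the previous proof, $x$ carries one contracted edge, or two edges of opposite slopes, or three spanning edges. The existence of $f_x$ implies that the special points of $C_x$ differ by torsion.

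Given two special points, $B_\beta$ surjects onto the modular curve $X_1(m)$, where $m$ is the order of their difference. This modular curve has a cusp at which the two points lie on the same component of the N\'eron polygon. If $C_x$ had at most two special points, we would thus obtain a loop, contradicting Lemma~\ref{lem-loop}. So $x$ is ordinary. By stability and Lemma~\ref{lem-moments}, so are all other vertices.

Now choose such a cusp for the two special points which do not correspond to $e$. The third point lies on a different component, since otherwise there is a loop. The stable limit consists of two rational curves meeting in two points. The two new edges have the same endpoints, so they double an initial segment of $e$.
\end{proof}

\begin{proposition}\label{prop-move}
Let $\sigma$ be simple of genus $g-1$, and let $e$ be a bounded edge with endpoints $x$ and $y$.
\begin{enumerate}[\upshape(1)]
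\item If $(\sigma,x)$ occurs in $V$, then some $\sigma[e]$ appears in a test family of $V$.
\item If $\sigma[e]$ appears in a test family of $V$, then $(\sigma,y)$ occurs in $V$, and so does an opening of $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be a primitive character with $\chi(u_e)=0$. Suppose that a doubled segment of $e$ is attached at $x$. On the rational curve $C_x$, the function $\chi\circ f_x$ has one zero and one pole, of some order $d_x>0$. Put them at $0$ and $\infty$, and put the points of the two parallel edges at $1$ and $\lambda_x$. The ratio of the values of $\chi$ at these two points is $\lambda_x^{d_x}$.

Since $\chi$ has slope zero on both parallel edges, this ratio is the same at the other end of the segment. Thus
\begin{equation}\label{eq-ratio}
\lambda_x^{d_x}=\lambda_y^{d_y}\ \text{ if all of $e$ is doubled},\qquad \lambda_x^{d_x}=1\ \text{ if the segment ends at a flat vertex}.
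\end{equation}
If only part of $e$ is doubled, all pointed curves therefore have constant moduli, and all lengths are harmonic. By rigidity, the vertices of $\sigma$ stay fixed as long as the type is $(\sigma,x)$ or has a doubled segment.

(1) By Lemma~\ref{lem-realize}(1), some $K$-point of type $(\sigma,x)$ passes through $k$ generic points, and so lies in a test family. Follow a path in $\Sigma$ from this point to a simple type. The type first changes on leaving a vertex $\beta$ at which $C_x$ varies. Lemma~\ref{lem-cusp} gives a direction along which an initial segment of $e$ is doubled. Its length is increasing, harmonic and bounded. We can therefore continue along $\Sigma$, strictly increasing it, until the segment reaches $y$.

(2) In the same way we find a vertex $\beta$ of type $\sigma[e]$ at which $\lambda_x$ or $\lambda_y$ is nonconstant. By \eqref{eq-ratio} both are nonconstant, and they have the same zeros. A common zero gives an opening of $e$.

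At a point of $B_\beta$ where $\lambda_x=1$, the doubled segment detaches from $x$. Its distance from $x$ is then increasing, harmonic and bounded. We continue along $\Sigma$, strictly increasing this distance, until the segment collapses. This creates a vertex of genus one with nonconstant $j$-invariant, either in the interior of $e$ or at $y$. By Lemma~\ref{lem-cusp}, it is at $y$.
\end{proof}

Let $\cS$ be the set of simple types $\sigma$ of genus $g-1$ such that $(\sigma,x)$ occurs in $V$ for some vertex $x$. It is nonempty by Lemmas~\ref{lem-hodge} and~\ref{lem-cusp}. By Proposition~\ref{prop-move}, if $\sigma\in\cS$ then $(\sigma,x)$ occurs for \emph{every} vertex $x$.

\subsection{Last step in the proof of Theorem~\ref{thmA}: descent along a short cycle}\label{sec-descent}

\begin{definition}
A \emph{triangle} in a simple type is a cycle with three edges, each of which is called a \emph{base}. A \emph{trapezoid} is a cycle with four edges, in which two opposite edges can be collapsed simultaneously while no other edge of the type collapses. The other two edges are parallel and are called its \emph{bases}. A \emph{short cycle} is a triangle or a trapezoid.
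\end{definition}

\begin{lemma}\label{lem-short}
Some type in $\cS$ has a short cycle.
\end{lemma}

\begin{proof}
Suppose not, and take $\sigma\in\cS$. It has $n+2g-4$ vertices and contains a cycle. This cycle is not a triangle, so there are at least four vertices.

By Lemma~\ref{lem-realize}, $\sigma$ appears in a test family of some Severi component of genus $g-1$. We do not assume any relation between this component and $V$. By Lemma~\ref{lem-hodge}, there is a path in the graph $\Sigma$ of this family from $\sigma$ to a type with a vertex of genus one. Along it, Lemma~\ref{lem-moments} applies with $\rho\leq1$. We claim that after leaving a type in $\cS$, the path meets no vertex of positive genus before it reaches another type in $\cS$. This contradicts the choice of the path.

The path can leave a simple type $\sigma\in\cS$ only by collapsing edges. The resulting type has only spanning vertices and no contracted edges. If a cycle collapses, then $\rho=0$ and the new vertex is trivalent of genus one. The collapsed subgraph then has three vertices, and is a triangle. If two four-valent vertices appear, then $\sigma$ has a trapezoid by Lemma~\ref{lem-moments}(4). Both cases are excluded, so exactly one edge collapses. From here until the next simple type, the moments are constant by rigidity.

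A spanning four-valent vertex without contracted edges has at most one non-simple resolution, since no three of its edges are parallel. There are two possibilities for this resolution.
\begin{itemize}
\item The new edge is contracted. Its endpoints lie at the crossing of two fixed lines, so all vertices are fixed. The path can leave this type only by returning to the same four-valent type, and we ignore such excursions.
\item One new vertex is flat and the other is ordinary. Only the flat vertex can move. It slides along a line until it meets a neighbour. It cannot meet two neighbours at once, by Lemma~\ref{lem-moments}(3). So we reach a type with one four-valent vertex, whose only non-simple resolution is the one we came from.
\end{itemize}
Hence the next simple type $\sigma'$ is reached by collapses and resolutions which create no vertex of positive genus. They involve at most three vertices of $\sigma$: the two endpoints of the first collapsed edge, and possibly the neighbour which the flat vertex meets in the other direction.

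Choose a fourth vertex $x$ and give it genus one throughout. The type $(\sigma,x)$ occurs in $V$. By Lemma~\ref{lem-realize}(1) and (2), so does every type in the sequence. Thus $\sigma'\in\cS$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Among all bases of short cycles of types in $\cS$, choose a base $e$ of least weight, in a type $\sigma$. By Proposition~\ref{prop-move}, an opening $\tau$ of $e$ occurs in $V$. The two edges of the short cycle adjacent to $e$ lie on the same side of $e$. In $\tau$ they are therefore attached to the same copy $e_1$ of $e$. Let $e_2$ be the other copy. Its weight is less than that of $e$. We show that it is a base of a short cycle of a type in $\cS$.

Suppose first that the short cycle is a triangle. Then $e_1$ lies in a triangle of $\tau$. The lines of the three edges leaving this triangle are concurrent, because their slopes and their moments sum to zero. By balancing, each line passes through the interior of the triangle, so their common point is interior. Shrinking the triangle to this point only lengthens the three edges. By Lemma~\ref{lem-realize}(1), we obtain a type $(\sigma',x)$ which occurs in $V$. So $\sigma'\in\cS$, and $x$ forms a triangle with the endpoints of $e_2$.

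Suppose now that the short cycle is a trapezoid, with second base $e_0$. Start with a curve in the cone of $\sigma$ on which $e_0$ and $e$ coincide and no further edges are collapsed. Regard it as a curve in the cone of $\tau$ on which $e_0,e_1,e_2$ coincide. Perturb the moments along the two quadrilaterals between these edges. This displaces the three edges transversally by small amounts $\epsilon_0\leq\epsilon_1\leq\epsilon_2$, subject only to the vanishing of their weighted sum.

Choose $\epsilon_0=\epsilon_1<\epsilon_2$. The resulting type is $\sigma'[e']$, where $\sigma'$ is simple and $e'$ is obtained by merging $e_0$ and $e_1$. The type $\sigma'$ has a trapezoid with bases $e'$ and $e_2$. After a further small perturbation within $\sigma'[e']$, the curve passes through $k$ generic points. By Lemma~\ref{lem-realize}(1) for $\tau$, it appears in a test family of $V$. Proposition~\ref{prop-move}(2) gives $\sigma'\in\cS$.

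Both cases contradict the choice of $e$. So $V$ degenerates to genus $g-1$.
\end{proof}

\section{Classifying the components}\label{sec-classification}

Put $r=3$ in case (i) of Theorem~\ref{thmB} and $r=2$ in case (ii). We use only the following properties:
\begin{itemize}
\item $n\geq3r+4$, and hence $n>4r$;
\item every line through the origin misses at least $2r+1$ of the $v_i$;
\item $G$ is cyclic if $r=2$.
\end{itemize}
We first treat curves of arithmetic genus at most $r$. We then compute the monodromy of the nodes in genus $r-1$, and deduce the classification.

\subsection{Fibers of the Abel--Jacobi map}
Let $X$ be an integral projective curve of arithmetic genus $a$, with smooth locus $X^\circ$. Put $J=\Pic^0(X)$. For $\varphi\in H^1(X,G)$, viewed in $L_0\otimes J$ by \eqref{eq-abel}, set
\[
Z(X,\varphi)=\Bigl\{(p_1,\dots,p_n)\in(X^\circ)^n:\ \sum v_i\otimes[p_i]=\varphi\Bigr\}.
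\]

\begin{lemma}\label{lem-weil}
If $a\leq r$, then $Z(X,\varphi)$ is irreducible of dimension $n-2a$ and lies in no diagonal $p_i=p_j$. If $a>r$, then its dimension is less than $n-2r$.
\end{lemma}

\begin{proof}
By spreading out, it suffices to work over a finite field of large characteristic, with a rational point $o\in X^\circ$. We count points over its extensions $\FF_q$. For a character $\psi$ of $L_0\otimes J(\FF_q)$, put $\psi_i=\psi(v_i\otimes\cdot)$. Then
\[
\#Z(X,\varphi)(\FF_q)=\frac1{\#J(\FF_q)^2}\sum_\psi\overline{\psi(\varphi)}\prod_{i=1}^n\ \sum_{p\in X^\circ(\FF_q)}\psi_i([p-o]).
\]
The inner sum is $q+O(q^{1/2})$ if $\psi_i$ is trivial. Otherwise $\psi_i$ gives a ray class character of bounded conductor on the normalization of $X$, which is nontrivial in degree zero. The sum is then $O(q^{1/2})$ by the Riemann hypothesis for its $L$-function \cite[App.~V]{We}. We also have $\#J(\FF_q)\sim q^a$.

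Sort the characters by the set of those $v_i$ for which $\psi_i$ is trivial.
\begin{itemize}
\item This set contains all the $v_i$ only for $\psi=1$, because they generate $L_0$. The product is then $(1+o(1))q^n$.
\item There are $O(1)$ other characters for which it contains two independent vectors. For each, the product is $O(q^{n-1/2})$.
\item There are $O(q^a)$ characters for which it is nonempty and lies in a line. For each, the product is $O(q^{n-r-1/2})$.
\item For each of the remaining $O(q^{2a})$ characters, the product is $O(q^{n/2})$.
\end{itemize}
Hence
\[
\#Z(X,\varphi)(\FF_q)=(1+o(1))q^{n-2a}+O(q^{n-a-r-1/2})+O(q^{n/2}).
\]
If $a>r$, this is $o(q^{n-2r})$. If $a\leq r$, it is asymptotic to $q^{n-2a}$. By the Lang--Weil estimates there is then exactly one geometric component of top dimension, and this dimension is $n-2a$. The locus is locally defined by $2a$ equations, so it has no smaller components.

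On a diagonal, two of the inner sums are replaced by a single sum of size $O(q)$. The bounds for the last two kinds of characters still hold, and the products for the first two kinds become $O(q^{n-1})$. So the diagonal contains $o(q^{n-2a})$ of the points.
\end{proof}

\subsection{Curves of small genus}
Consider the curves $X$ of arithmetic genus $a\leq r$ obtained from a smooth curve $C$ of genus $g$ by one of the following \emph{patterns}, in which all glued points are labelled:
\begin{enumerate}[(a)]
\item glue $a-g\leq2$ disjoint pairs of points to nodes;
\item glue three points transversally, so that $a=g+2$;
\item glue two points and their tangent lines to a tacnode, so that $a=g+2$.
\end{enumerate}

\begin{proposition}\label{prop-patterns}
For a fixed pattern, the irreducible components of the space of maps $X\smallsetminus P\to T$ with contact vectors $v_i$ correspond bijectively to the monodromy orbits on $H^1(X,G)$. Their dimension is $n+g-1$ in case \textup{(a)}, and $n+g-2$ in cases \textup{(b)} and \textup{(c)}. The general map in each component is birational onto its image. In case \textup{(c)}, it is also immersive at the two glued points.
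\end{proposition}

\begin{proof}
The pairs $(X,\varphi)$ form a finite \'etale cover of the smooth irreducible moduli space of curves with the given pattern. Modulo translations, the fiber of the space of maps over $(X,\varphi)$ is the complement of the diagonals in $Z(X,\varphi)$. By Lemma~\ref{lem-weil}, all fibers are nonempty and irreducible of the expected dimension. Every component of the total space has at least the expected dimension. This gives the bijection and the dimensions.

In case (c), if the derivative vanishes at one glued point, then it vanishes at both. The map then factors through a fixed curve of arithmetic genus $a+1$. The point count in Lemma~\ref{lem-weil} shows that such maps form a proper subset of the fiber.

Suppose that the general map is a cover of degree $d\geq2$ of a birational map of genus $g'$ with $n'\geq3$ contact points. Put $\nu=2g'-2+n'\geq1$. The cover has at most $2g-2+n-d\nu$ branch points away from the contact points. By Lemma~\ref{lem-dim}, such maps from $C$ depend on at most
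\[
(n'+g'-1)+(2g-2+n-d\nu)=(n+g-1)+(g-g')-(d-1)\nu
\]
parameters. The gluing data add at most one parameter for each singular point of $X$. Comparing with the dimension of the component gives $(d-1)\nu\leq a\leq r$ for each pattern. But then
\[
n\leq dn'\leq d(\nu+2)\leq3(d-1)\nu+3\leq3r+3,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor-small}
Let $g\leq r$.
\begin{enumerate}[\upshape(1)]
\item Each pair admissible in genus $g$ belongs to exactly one Severi component $U$ of genus $g$.
\item Let $j\in\{1,2\}$ with $g+j\leq r$, and let $\alpha_1,\dots,\alpha_j\in N/L$. A general curve of $U$ has $j$ distinct nodes which can be oriented to have these classes. Monodromy is transitive on such ordered $j$-tuples of oriented nodes.
\item If $g=r-2$, then $U$ contains divisors as in Lemma~\textup{\ref{lem-dim}(3)} with a tacnode of any prescribed class. It also contains such divisors with a triple point whose pairs of branches have prescribed classes $\alpha$, $\beta$ and $\alpha+\beta$.
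\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Proposition~\ref{prop-patterns} with $X=C$ and the theorem of Edmonds. For the other parts, the group $H_1(X,\ZZ)$ is generated by $H_1(C,\ZZ)$ and paths joining glued points. Moving a glued point around a loop $\gamma$ in $C$ changes the value of $\varphi$ on the corresponding path by $\varphi(\gamma)$. So an orbit on $H^1(X,G)$ is the same as an admissible pair $(L,c)$ together with arbitrary classes in $N/L$ for these paths.

By Proposition~\ref{prop-patterns}, the corresponding space of maps is irreducible and maps generically finitely to $U$. Its image is dense in case (a), and is a divisor in cases (b) and (c).
\end{proof}

\begin{proposition}\label{prop-symmetric}
Let $V$ be a Severi component of genus $r-1$ with $L=N$. Its monodromy acts on the nodes as the full symmetric group.
\end{proposition}

\begin{proof}
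We can write $V=U_{\{b\}}$, where $U$ has genus $r-2$. For $r=3$ this is Theorem~\ref{thmA}. For $r=2$, take the rational component $U$ and a node $b$ whose class generates $G$, and apply Corollary~\ref{cor-small}(1). In either case the class $\beta$ of $b$ generates $N/L(U)$, where $L(U)$ is the lattice of $U$.

Identify the nodes of $V$ with the nodes of $U$ other than $b$. A loop in $U$ whose monodromy fixes $b$ can be pushed into the branch which smooths $b$. So its permutation also belongs to the monodromy group of $V$.

A tacnode of class $\alpha$ deforms to $y^2=(x^2-\epsilon)^2$. As $\epsilon$ goes around zero, two nodes of class $\alpha$ are exchanged and all others are fixed. By Corollary~\ref{cor-small}(2) with $j=2$, the monodromy group of $U$ contains the transposition of any two nodes whose classes agree up to sign. The same then holds for $V$, for nodes other than $b$.

Next take a triple point with classes $\alpha$, $\beta$ and $\alpha+\beta$. It deforms to three nodes with these classes. By Corollary~\ref{cor-small}(2) with $j=1$, we can transport the nearby curve to our base curve so that the node of class $\beta$ becomes $b$. By versality, $V$ contains curves with the local equations
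\[
(xy-\epsilon)(x+y-\delta)=0,
\]
where $\epsilon$ smooths $b$. A loop around $\delta^2=4\epsilon$ exchanges the other two nodes and fixes the rest.

Thus, for every $\alpha$, the monodromy group of $V$ contains a transposition of a node of class $\alpha$ with a node of class $\alpha+\beta$. Since $\beta$ generates, all these transpositions form a connected graph on the set of nodes. They generate the symmetric group.
\end{proof}

\subsection{Last step in the proof of Theorem~\ref{thmB}: arbitrary genus}

\begin{proof}[Proof of Theorem~\ref{thmB}]
A map with lattice $L$ lifts to the torus $L\otimes\CC^*$, uniquely up to a finite group of translations. Translations preserve each component. By Lemma~\ref{lem-dim}(2), lifting gives a bijection between the Severi components with lattice $L$ for the two tori. The three properties listed at the start of this section persist when $N$ is replaced by $L$. So it suffices to classify the components with $L=N$.

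The bound $g\leq I(N)$ is necessary, since $I(N)$ is the arithmetic genus of the image. The case $g\leq r$ is Corollary~\ref{cor-small}(1), so let $g>r$. Every pair $(L,c)$ is admissible in genus $r-1$; for $r=2$ this holds because $G$ is cyclic. Write $U(L,c)$ for the corresponding component of genus $r-1$.

\smallskip
\noindent\emph{Existence.} A general curve of $U(N,c)$ has $I(N)-r+1$ nodes. If $g\leq I(N)$, smoothing $g-r+1$ of them gives a component of genus $g$ with invariants $(N,c)$.

\smallskip
\noindent\emph{Uniqueness.} Let $V$ have genus $g$ and invariants $(N,c)$. By Theorem~\ref{thmA}, it degenerates to some $U=U(L',c')$. Choose $U$ with $L'$ maximal, and write $V=U_A$.

Suppose that $L'\neq N$. Then some node $b\in A$ has nonzero class. The component $U_{\{b\}}\prec V$ has genus $r$ and invariants $(L'',c'')$ with $L''\supsetneq L'$. By Corollary~\ref{cor-small}(2), a general curve of $U(L'',c'')$ has a node of class zero. Smoothing it gives a component of genus $r$ with invariants $(L'',c'')$, which equals $U_{\{b\}}$ by Corollary~\ref{cor-small}(1). So $U(L'',c'')\prec V$, contradicting maximality.

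Hence $L'=N$, and then $c'=c$. By Proposition~\ref{prop-symmetric}, the component $U_A$ depends only on $|A|=g-r+1$. So $V$ is determined by $g$ and $c$.

\smallskip
\noindent\emph{Rational curves.} Now let $g\geq1$ be arbitrary. A component which degenerates to genus zero has $c=0$, by \S\ref{sec-invariants}. Conversely, let $V$ have invariants $(N,0)$. Then $G$ is generated by $\min(g,2)$ elements. By Corollary~\ref{cor-small}(2), a general rational curve has $\min(g,2)$ nodes whose classes generate $G$. Smooth these, together with enough other nodes to reach genus $g$. The resulting component has invariants $(N,0)$, so it is $V$.
\end{proof}

\subsection{Examples}
The first example shows that the Weil pairing alone does not separate the components.

\begin{example}
Consider plane curves of degree $2d$ which are simply tangent to the three coordinate lines at every point where they meet them. Here $n=3d$ and $L_0=2N$. Hypothesis (i) holds for $d\geq5$. There are five lattices:
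\[
\begin{array}{c|c|c}
L&m(L)&I(L)\\ \hline
2N&1&(d-1)(d-2)/2\\
\text{three lattices of index }2&1&(d-1)^2\\
N&2&(d-1)(2d-1)
\end{array}
\]
There are six components for $2\leq g\leq(d-1)(d-2)/2$. There are then five up to $g=(d-1)^2$, and two up to $g=(d-1)(2d-1)$. In genus one there are five. In each of these genera, exactly one component has nontrivial Weil pairing, and it is the only one which does not degenerate to genus zero. In particular, the assumption $g\geq2$ in Theorem~\ref{thmA} is necessary.
\end{example}

The second example shows that the classification can fail when all but four contact vectors lie on a line.

\begin{example}\label{ex-kite}
Take two copies of each of $(\pm1,0)$ and $d$ copies of each of $(0,\pm2)$. Then $n=2d+4$, the contact orders are coprime, and $G=\ZZ/2$. There are just two admissible pairs in each positive genus. The curves have equations
\[
A(x)^2y^2+Q(x)y+B(x)^2=0,\qquad\deg A=\deg B=d,\quad\deg Q\leq2d.
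\]
The discriminant factors as $(Q-2AB)(Q+2AB)$.

Let $d\geq g+1$, and let $s,s'\geq0$ with $s+s'=g+1$. Choose the two factors to be general polynomials of degree $2d$ with $2s$ and $2s'$ simple roots, all other roots being double. They determine $Q$ and $AB$, and we factor $AB$ in any way. The resulting curves have genus $g$ and depend on $2d+g+3=n+g-1$ parameters. The unordered pair $\{s,s'\}$ is determined by the curve. So there are at least $\lfloor(g+3)/2\rfloor$ Severi components, which is more than two for $g\geq3$.
\end{example}

\begin{thebibliography}{CHT25}

\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. 256 (1981).

\bibitem[BCK]{BCK} T.~Blomme, F.~Carocci and A.~Urundolil Kumaran, \emph{A correlated refinement of the double double ramification cycle}, arXiv:2606.11154.

\bibitem[CH]{CH} L.~Caporaso and J.~Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).

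\bibitem[CHT22]{CHT22} K.~Christ, X.~He and I.~Tyomkin, \emph{Degeneration of curves on some polarized toric surfaces}, J. Reine Angew. Math. 787 (2022).

\bibitem[CHT23]{CHT23} K.~Christ, X.~He and I.~Tyomkin, \emph{On the Severi problem in arbitrary characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. 137 (2023).

\bibitem[CHT25]{CHT25} K.~Christ, X.~He and I.~Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.

\bibitem[DH]{DH} S.~Diaz and J.~Harris, \emph{Geometry of the Severi variety}, Trans. Amer. Math. Soc. 309 (1988).

\bibitem[Ed]{Ed} A.~L.~Edmonds, \emph{Surface symmetry I}, Michigan Math. J. 29 (1982).

\bibitem[Fay]{Fay} J.~D.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[GM]{GM} A.~Gathmann and H.~Markwig, \emph{The numbers of tropical plane curves through points in general position}, J. Reine Angew. Math. 602 (2007).

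\bibitem[Ha]{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).

\bibitem[La]{La} L.~Lang, \emph{Monodromy of rational curves on toric surfaces}, J. Topol. 13 (2020).

\bibitem[LT]{LT} L.~Lang and I.~Tyomkin, \emph{A note on the Severi problem for toric surfaces}, Math. Ann. 385 (2023).

\bibitem[Mi05]{Mi05} G.~Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\RR^2$}, J. Amer. Math. Soc. 18 (2005).

\bibitem[Mi17]{Mi17} G.~Mikhalkin, \emph{Quantum indices and refined enumeration of real plane curves}, Acta Math. 219 (2017).

\bibitem[Ty]{Ty} I.~Tyomkin, \emph{An example of a reducible Severi variety}, arXiv:1311.6124.

\bibitem[Wa]{Wa} B.~Wajnryb, \emph{Orbits of Hurwitz action for coverings of a sphere with two special fibers}, Indag. Math. (N.S.) 7 (1996).

\bibitem[We]{We} A.~Weil, \emph{Basic number theory}, 3rd ed., Springer, 1974.

\bibitem[Za]{Za} A.~Zahariuc, \emph{The irreducibility of the generalized Severi varieties}, Proc. Lond. Math. Soc. 119 (2019).

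\end{thebibliography}

\end{document}
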